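\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}

\def\z{\zeta}
\def\w{\wedge}
\def\dbar{\bar\partial}
\def\ddbar{\partial\dbar}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\B{{\mathbb B}}
\def\Cn{\C^n}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\dist{{\rm dist}}
\def\vol{{\rm vol}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}

\begin{document}

\title{The Henkin--Skoda theorem in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a smoothly bounded strictly pseudoconvex domain in an
$n$-dimensional Stein manifold, and let $X$ be an analytic subset of $D$
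of codimension $k$. We prove that if the $k$th power of the boundary
distance is integrable over $X$, then $X$ is the common zero set of $n+1$
functions in the Nevanlinna class. Nothing is assumed about the
singularities of $X$ or the topology of $D$. The weight is optimal, and
the condition is necessary as well as sufficient for sets of bounded local
volume. As an application of the method, we extend Varopoulos' theorem on
zeros of Hardy functions to all codimensions. Finally, we obtain a
corresponding sufficient condition, in terms of the Bergman kernel, in
every smoothly bounded convex domain.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A sequence $\{a_j\}$ in the unit disc is the zero set of a function in the
Nevanlinna class precisely when it satisfies the Blaschke condition
$\sum (1-|a_j|)<\infty$, and the function can then be written down as a
product. In several variables no such product is available. Henkin
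\cite{HE} and Skoda \cite{SK2} nevertheless found the right analog in a
strictly pseudoconvex domain $D$. Provided that there is no topological
obstruction, a hypersurface $X$ is the zero set of a function in the
Nevanlinna class $N(D)$ if and only if
\[
\int_X \delta \, d\sigma < \infty ,
\]
where $\delta$ is the distance to the boundary and $d\sigma$ is the volume
element of $X$. The weighted integral formulas in their proofs were
developed into a general method by Berndtsson and Andersson \cite{BA}.
G\"otmark \cite{GO} constructed such formulas on manifolds, and pointed to
the Henkin--Skoda theorem as an application in Stein manifolds.

The theorem has been extended to domains of finite type in $\C^2$
\cite{CNS} and to convex domains of finite type \cite{BCD}, \cite{CU},
\cite{DM}. Varopoulos \cite{VA} showed that a uniform version of the
Blaschke condition gives a function in some Hardy space, and Alexandre
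\cite{AL} did the same in convex domains of finite type. All these results
concern hypersurfaces. They rest on the Poincar\'e--Lelong equation
$dd^c\log|f|^2=[X]$, which makes the problem linear, and which has no linear
counterpart for a system of several equations.

For sets of higher codimension in $\Cn$, Skoda \cite{SK1} proved that the
growth of the volume controls the growth of a system of $n+1$ defining
equations. He constructed a plurisubharmonic function with poles on $X$,
and used it as a weight in H\"ormander's estimate. If this is done on
Euclidean balls in a bounded domain, one obtains a bound for $\log|f|$ by a
negative power of $\delta$, which is far from membership in the Nevanlinna
class. We know of no earlier version of the Henkin--Skoda theorem for
analytic sets of arbitrary codimension.

In this article we prove such a theorem. If $X$ has pure codimension $k$
in a strictly pseudoconvex domain $D$, and
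\be \label{intro}
\int_X \delta^k \, d\sigma < \infty ,
\ee
then $X$ is the common zero set of $n+1$ functions in $N(D)$
(Theorem \ref{main}). Moreover, the Nevanlinna functions which vanish on
$X$ generate its ideal at all regular points and all isolated singular
points. Sets of mixed dimension are also allowed. For discrete sets,
(\ref{intro}) reads $\sum\delta(a_j)^n<\infty$.

In Section \ref{secdbar} we prove the boundary estimate for the
$\dbar$-equation that we need. The method is described in Section
\ref{secmethod}. As in \cite{GO}, we start from a holomorphic section
$\eta$ which defines the diagonal, and from the Chern curvature of the
bundle in which it takes values. We give this bundle a complete metric, and
use $\eta$ to write down a potential for $X$. The point is that the negative
part of the Hessian of this potential depends linearly on the local volume of
$X$, with constants which do not deteriorate at the boundary. In Section
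\ref{secspc} we compensate for the negative part by means of weights, and
obtain the main theorem. Section \ref{sechardy} contains the extension of
Varopoulos' theorem.

In Section \ref{secnec} we show that $\delta^k$ cannot be replaced by any
weight which is $o(\delta^k)$, and that (\ref{intro}) characterizes the
Nevanlinna zero sets among all sets of bounded local volume. Without some
restriction the converse is false, because of the phenomenon discovered by
Cornalba and Shiffman \cite{CS}. Section \ref{secconvex} treats convex
domains, without any assumption on the type.

\section{Weighted solutions of the $\dbar$-equation}
\label{secdbar}

Throughout, $M$ is a Stein manifold of dimension $n\geq2$, and
$D\subset\subset M$ is a domain with a smooth defining function $\rho$ which
is plurisubharmonic near $\bar D$. We put $\delta=-\rho$, which is comparable
to the boundary distance. We fix a K\"ahler form $\beta$ on $M$, and use it to
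define the volume element $dV$, the area element $dS$ of real hypersurfaces
and the volume element $d\sigma$ of analytic sets. Our normalization is
$dd^c=(i/2\pi)\ddbar$, and $\B$ is the unit ball in $\Cn$.

For a function $u\geq0$ on $D$ we set
\[
I_t(u)=\int_{\delta=t}u\,dS, \qquad
\langle u\rangle=\sup_{1/2\leq\alpha<1}(1-\alpha)\int_D u\,\delta^{-\alpha}dV .
\]
We say that $u$ has \emph{bounded means} if $I_t(u)$ stays bounded as
$t\to0$. A holomorphic function $f$ belongs to $N(D)$ if $\log^+|f|$ has
bounded means, and to $H^p(D)$ if $|f|^p$ has bounded means.

\begin{lma} \label{means}
There are $t_0>0$ and $C$ such that every continuous plurisubharmonic
function $u\geq0$ on $D$ satisfies
\be \label{three}
I_t(u)\leq C\left(I_{t_1}(u)+I_{t_0}(u)\right), \qquad 0<t_1\leq t\leq t_0 .
\ee
Such a function has bounded means if and only if $\langle u\rangle<\infty$.
\end{lma}

\begin{proof}
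Near $\partial D$ put $p=|\nabla\delta|^{-2}$ and
$J(t)=I_t(u/|\nabla\delta|)$. Since $\beta$ is K\"ahler, $u$ is subharmonic.
Thus for a test function $\chi\geq0$ of one variable, supported in a small
interval to the right of $0$, we have
\[
0\leq\int u\,\Delta(\chi(\delta)p)\,dV
\leq\int J\chi''\,dt+C\int J\,(|\chi'|+\chi)\,dt .
\]
Let $\chi$ tend to the Green function of the interval $[t_1,t_0]$ with pole
at $t$, extended by zero. This gives
\[
J(t)\leq\max(J(t_1),J(t_0))+C't_0\sup_{[t_1,t_0]}J ,
\]
and (\ref{three}) follows if $C't_0\leq1/2$.

For each fixed $\tau>0$ we have
$(1-\alpha)\int_0^\tau t^{-\alpha}dt=\tau^{1-\alpha}$, which tends to $1$ as
$\alpha\to1$. By the coarea formula, bounded means therefore imply
$\langle u\rangle<\infty$, while $\langle u\rangle<\infty$ implies
$\liminf_{t\to0}I_t(u)<\infty$. In the latter case (\ref{three}) shows that
the means are bounded.
\end{proof}

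The next result is a form of Berndtsson's boundary estimates \cite{BE}. We
include a proof, which uses the device of Berndtsson and Charpentier
\cite{BC} and treats the support of the data as in B\l ocki \cite{BL}; see
also \cite{CH} for the passage to the limit $\alpha\to1$.

\begin{prop} \label{solve}
Let $\varphi\not\equiv-\infty$ be plurisubharmonic in $D$, and let $f$ be a
smooth $\dbar$-closed $(0,1)$-form with compact support in $D$ such that
$\int|f|^2e^{-\varphi}dV<\infty$. Then there is a function $v$ with
$\dbar v=f$ and $\langle|v|^2e^{-\varphi}\rangle<\infty$.
\end{prop}

\begin{proof}
Choose a smooth function $\psi_0$ on $M$ with
$i\ddbar\psi_0+{\rm Ric}(\beta)\geq\beta$ on $\bar D$, and put
$dV'=e^{-\psi_0}dV$. We use H\"ormander's estimate in the following form
\cite[Chapter VIII]{DE}. If $D'\subset D$ is Stein, $\Phi$ is smooth and
plurisubharmonic, and $g$ is a $\dbar$-closed $(0,1)$-form, then the solution
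of $\dbar u=g$ which is minimal in $L^2(D',e^{-\Phi}dV')$ satisfies
\[
\int_{D'}|u|^2e^{-\Phi}dV'\leq
\int_{D'}|g|^2_{\beta+i\ddbar\Phi}\,e^{-\Phi}dV'
\]
whenever the right hand side is finite.

Since $D$ is Stein, there are smooth plurisubharmonic functions $\varphi_j$
decreasing to $\varphi$ \cite{FN}. Let $v_j$ be the minimal solution of
$\dbar v_j=f$ in $L^2(D_j,e^{-\varphi_j}dV')$, where $D_j=\{\delta>1/j\}$.
The function $\psi=-\log\delta$ is smooth on $\bar D_j$, and
$i\ddbar\psi\geq i\partial\psi\w\dbar\psi$. For $1/2\leq\alpha<1$, the
function $v_je^{\alpha\psi}$ is orthogonal to the holomorphic functions with
respect to the weight $\varphi_j+\alpha\psi$. Hence
\[
\int_{D_j}|v_j|^2e^{\alpha\psi-\varphi_j}dV'\leq
\int_{D_j}|f+\alpha v_j\dbar\psi|^2_\gamma\,e^{\alpha\psi-\varphi_j}dV',
\]
where $\gamma=\beta+\alpha i\partial\psi\w\dbar\psi$. Now
\[
|\alpha\dbar\psi|^2_\gamma=
\alpha\,\frac{\alpha|\dbar\psi|_\beta^2}{1+\alpha|\dbar\psi|_\beta^2}.
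\]
This is at most $\alpha$ everywhere, and at most $\alpha(1-c)$ on the support
of $f$, with $c>0$ independent of $\alpha$ and $j$. It follows that
\[
|f+\alpha v_j\dbar\psi|^2_\gamma\leq\alpha|v_j|^2+(1+1/c)|f|^2_\beta ,
\]
and so
\[
(1-\alpha)\int_{D_j}|v_j|^2e^{-\varphi_j}\delta^{-\alpha}dV
\leq C\int|f|^2e^{-\varphi}dV ,
\]
where $C$ is independent of $\alpha$ and $j$. Note that $v_j$ does not depend
on $\alpha$. A subsequence converges weakly in $L^2_{loc}$ to a solution $v$.
By weak lower semicontinuity and monotone convergence, $v$ satisfies the same
estimate over $D$, with $\varphi$ in place of $\varphi_j$, for every $\alpha$.
\end{proof}

\section{A method for finding defining functions on manifolds}
\label{secmethod}

Let $X\neq D$ be an analytic subset of $D$. For $0\leq d\leq n-1$ we denote by
$X_d$ the union of its irreducible components of dimension $d$. Integrals over
$X_d$ are taken over the regular part, and an integral over $X_0$ is a sum.

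In view of Proposition \ref{solve}, we want a plurisubharmonic function with
poles along $X$ and with a majorant which has bounded means. If $X$ is
discrete, one can add up logarithmic poles which are cut off at a fixed
hyperbolic distance, and then correct the Hessian. We will find an integral
over $X$ which plays the same role in all dimensions.

Let $E\to D_z\times D_\z$ be the pullback of the holomorphic tangent bundle of
$D_\z$. A K\"ahler form $\omega$ on $D$ gives a Hermitian metric on $E$.

\begin{df} \label{bg}
Let $\omega$ be a K\"ahler form on $D$ and $\eta$ a holomorphic section of
$E$. The pair $(\omega,\eta)$ has \emph{bounded geometry} if for each $a\in D$
there is an injective holomorphic map $T_a:\B\to D$ with $T_a(0)=a$ such that
the following holds, with constants independent of $a$.

a) The coefficients of $T_a^\ast\omega$ are bounded in $C^2(\B)$, and
$T_a^\ast\omega\geq c\,dd^c|w|^2$.

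b) For $w,\tilde w\in\B$ we have
\[
|dT_a(\tilde w)^{-1}\eta(T_aw,T_a\tilde w)-(\tilde w-w)|\leq C|\tilde w-w|^2 .
\]
\end{df}

Fix such a pair. From now on $\dist(z,\z)$ and the balls $B(a,s)$ refer to
$\omega$. A path from $a$ which leaves $T_a(r\B)$ has length $\gtrsim r$. We
can therefore fix $s>0$ so small that $B(a,2s)\subset T_a(\frac12\B)$ for all
$a$, and
\[
|\eta(z,\z)|\asymp\dist(z,\z) \quad\textrm{when}\quad \dist(z,\z)<s .
\]
Choose $\epsilon>0$ such that $|\eta|^2\geq\epsilon$ when
$s/2\leq\dist(z,\z)<s$. Choose also a smooth function $\kappa\leq0$ with
$\kappa(t)=t$ for $t\leq-1$ and $\kappa(t)=0$ for $t\geq0$. We set
\[
G(z,\z)=\kappa\left(\log(|\eta|^2/\epsilon)\right)
\quad\textrm{if } \dist(z,\z)<s ,
\]
and $G=0$ otherwise. Then $G\leq0$ is smooth outside the diagonal, and it
vanishes when $\dist(z,\z)\geq s/2$.

\begin{lma} \label{kernel}
There is a constant $A$ such that $\Omega=A(\omega(z)+\omega(\z))$ satisfies
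$\Omega+dd^cG\geq0$ outside the diagonal of $D\times D$.
\end{lma}

\begin{proof}
We may assume that $\dist(z,\z)<s$. Let $\Theta$ be the Chern curvature of
$E$. It is bounded with respect to $\omega$, by a). Where
$|\eta|^2<\epsilon/e$ we have, since $\eta$ is holomorphic,
\[
dd^cG=dd^c\log|\eta|^2\geq
-\frac{i}{2\pi}\frac{\langle\Theta\eta,\eta\rangle}{|\eta|^2}
\geq-C\omega(\z).
\]
At the remaining points we use the chart $T_z$ in both variables. There the
derivatives of $\eta$ are bounded, by b) and the Cauchy estimates, and
$|\eta|$ is bounded from below. Hence the second derivatives of $G$ are
uniformly bounded.
\end{proof}

Let $\mu$ be the measure on $X$ obtained by adding the measures
$\omega^d|_{X_d}$. We call
\[
m(z)=\mu(B(z,s))
\]
the \emph{local volume} of $X$. For $z\in D\setminus X_d$ we define
\be \label{potential}
U_d(z)=\int_{\z\in X_d}\Gamma , \qquad
\Gamma=G\sum_{j=0}^d(\Omega+dd^cG)^j\w\Omega^{d-j}.
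\ee
This is an intrinsic variant of the potential in \cite{SK1}. For a related
construction on compact manifolds, see \cite{VI}.

\begin{prop} \label{pot}
The function $U_d$ is smooth on $D\setminus X_d$, and there
\[
U_d\leq0, \qquad dd^cU_d\geq-(d+1)A^{d+1}m\,\omega .
\]
Near a regular point of $X_d$, in coordinates $(x,y)\in\C^d\times\C^{n-d}$
such that $X_d=\{y=0\}$, we have $U_d=\log|y|^2+\mathcal{O}(1)$.
\end{prop}

\begin{proof}
When $z$ varies in a small compact subset of $D\setminus X_d$, the form
$\Gamma$ is smooth near $X_d$, and its support in $\z$ lies in a fixed compact
set. Thus $U_d$ is smooth, and $U_d\leq0$ by Lemma \ref{kernel}. Since
$\Omega$ is closed, the sum telescopes:
\[
dd^c\Gamma=(\Omega+dd^cG)^{d+1}-\Omega^{d+1}.
\]
The first term is positive, and the difference vanishes when
$\dist(z,\z)\geq s$. Let $\tau(z)$ be a positive test form of bidegree
$(n-1,n-1)$ on $D\setminus X_d$. The current of integration over
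$D\times X_d$ is closed, so
\begin{eqnarray*}
\int_D U_d\,dd^c\tau &=& \int_{D\times X_d}dd^c\Gamma\w\tau
\ \geq\ -\int_{(D\times X_d)\cap\{\dist<s\}}\Omega^{d+1}\w\tau \\
&\geq& -(d+1)A^{d+1}\int_D m\,\omega\w\tau .
\end{eqnarray*}

The last statement is clear if $d=0$, so let $d\geq1$. Write $z=(x,y)$,
$\z=(x+t,0)$ and $r^2=|t|^2+|y|^2$. Up to a bounded error we need only
integrate over $|t|<c$, for a small fixed $c$. By b) we have $|\eta|^2=Q+R$,
where $Q=|\z-z|^2_{\omega(z)}$, and $R$ is smooth and vanishes to the third
order on the diagonal. Therefore
\[
G=\log Q+\mathcal{O}(1), \qquad dd^c_tG=dd^c_t\log Q+\mathcal{O}(r^{-1}),
\]
and $dd^c_t\log Q=\mathcal{O}(r^{-2})$. The integrand in (\ref{potential}) is
thus
\[
(\log Q+\mathcal{O}(1))(dd^c_t\log Q)^d+\mathcal{O}(r^{1-2d}|\log r|),
\]
and the last term has a bounded integral. By completing the square we can
write $Q=|u|^2+h^2$, where $u$ is an affine coordinate in place of $t$, and
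$h\asymp|y|$ does not depend on $t$. Then
\[
(dd^c_t\log Q)^d=h^2(|u|^2+h^2)^{-d-1}(dd^c|u|^2)^d
\]
is a probability measure on $\C^d$. By scaling, the integral of $\log Q$
against it is $\log h^2$ plus a constant, and the region $|t|\geq c$
contributes only $\mathcal{O}(h^2)$.
\end{proof}

\begin{df}
A family $\mathcal{F}$ of holomorphic functions on $D$ \emph{defines} $X$ if
its members vanish on $X$, some $n+1$ of them have no other common zero, and
$\mathcal{F}$ generates the ideal $\mathcal{I}_{X,x}$ at every $x\in X$ which
is a regular point or an isolated singular point.
\end{df}

\begin{thm} \label{general}
Assume that $(\omega,\eta)$ has bounded geometry, and that $H\geq0$ is a
continuous plurisubharmonic function on $D$ with $dd^cH\geq m\,\omega$. Then,
for a constant $C_0$ which depends only on $n$ and $A$, the space
\[
\mathcal{F}=\{f\in\mathcal{O}(D):\ f|_X=0,\
\langle|f|^2e^{-C_0H}\rangle<\infty\}
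\]
defines $X$.
\end{thm}

\begin{proof}
By Proposition \ref{pot}, the function
\[
\varphi=\sum_d(n-d)U_d+C_0H
\]
is plurisubharmonic on $D\setminus X$ if $C_0$ is large. Since
$\varphi\leq C_0H$, it extends plurisubharmonically to $D$. Near a regular
point of $X$ where the codimension is $k$, we have
$e^{-\varphi}\asymp|y|^{-2k}$. For a holomorphic germ $g$ at such a point,
$|g|^2e^{-\varphi}$ is therefore integrable if and only if $g$ vanishes on $X$.

Let $x$ be a point outside $X$, a regular point or an isolated singular point.
Take $g\in\mathcal{I}_{X,x}$ and an integer $N\geq1$. Choose a neighborhood
$V$ of $x$ on which $g$ is defined and vanishes on $X$, and which contains no
singular point of $X$ except possibly $x$. Let $\chi$ be a cutoff function
with support in $V$ which is $1$ near $x$. Let
$\lambda=\log|\iota-\iota(x)|^2$, where $\iota$ is a holomorphic embedding of
$M$ in a Euclidean space. The form $g\dbar\chi$ satisfies the hypothesis of
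Proposition \ref{solve} for the weight $\varphi+(N+n)\lambda$. If $v$ is the
resulting solution, then
\[
f=\chi g-v
\]
is holomorphic. Near $x$ the function $v$ is holomorphic, and
$|v|^2e^{-(N+n)\lambda}$ is integrable. Hence $f-g\in\mathfrak{m}_x^N$, where
$\mathfrak{m}_x$ is the maximal ideal. Near each regular point of $X$ other
than $x$, the function $|f|^2e^{-\varphi}$ is integrable. Since the regular
points are dense, $f$ vanishes on $X$. As $\lambda$ is bounded from above on
$D$ and $\varphi\leq C_0H$, we conclude that $f\in\mathcal{F}$.

If $x\notin X$ we can take $g=1$, and get $f\in\mathcal{F}$ with $f(x)\neq0$.
If $x\in X$, the Artin--Rees lemma gives
$\mathfrak{m}_x^N\cap\mathcal{I}_{X,x}\subset\mathfrak{m}_x\mathcal{I}_{X,x}$
for large $N$. Then $\mathcal{F}$ generates $\mathcal{I}_{X,x}$ by Nakayama's
lemma.

It remains to select $n+1$ functions, which is done as in \cite{SK1}. With the
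norm $\langle|f|^2e^{-C_0H}\rangle^{1/2}$, the space $\mathcal{F}$ is a Banach
space on which point evaluations are continuous. By Baire's theorem, for any
countable subset of $D\setminus X$ there is an $f\in\mathcal{F}$ which
vanishes nowhere on it. Suppose that $f_1,\ldots,f_j$ have been chosen so that
the irreducible components of their common zero set which are not contained in
$X$ have dimension at most $n-j$. Pick a point outside $X$ on each such
component, and take $f_{j+1}$ nonzero at all these points. The dimension then
drops by one, and after $n+1$ steps no such component is left.
\end{proof}

Since the condition on $H$ is linear in $\mu$, we can build $H$ by
superposition.

\begin{cor} \label{bumps}
Assume that $(\omega,\eta)$ has bounded geometry. Let $W>0$ be a continuous
function with $W(z)\asymp W(a)$ for $z\in B(a,s)$. Suppose that for each
$a\in D$ there is a continuous plurisubharmonic function $b_a\geq0$ on $D$
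such that
\[
dd^cb_a\geq\omega \textrm{ on } B(a,2s), \qquad
\sup_{0<t\leq t_0}I_t(b_a)\lesssim W(a).
\]
If $\int W\,d\mu<\infty$, then $X$ is defined by functions in $N(D)$.
\end{cor}

\begin{proof}
Let $\{a_j\}$ be a maximal subset of $D$ with mutual distances at least $s$.
Partition $D$ into Borel sets $Q_j\subset B(a_j,s)$, and put
\be \label{H}
H=\sum_j\mu(Q_j)\,b_{a_j}.
\ee
We have $\sum\mu(Q_j)W(a_j)\asymp\int W\,d\mu<\infty$, so $H$ has bounded
means. The submean inequality and the maximum principle give
$b_a\lesssim W(a)$ on each compact set, so the series converges locally
uniformly. If $Q_j$ meets $B(z,s)$, then $z\in B(a_j,2s)$. Thus
$dd^cH\geq m\,\omega$, and Theorem \ref{general} applies. For
$f\in\mathcal{F}$ we have
\[
\log^+|f|\leq|f|^2e^{-C_0H}+C_0H ,
\]
so $f\in N(D)$ by Lemma \ref{means}.
\end{proof}

\section{Zero sets in strictly pseudoconvex domains}
\label{secspc}

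In this section and the next two, $D$ is a smoothly bounded strictly
pseudoconvex domain in $M$, and $\rho$ is chosen to be strictly
plurisubharmonic near $\bar D$. We take
\[
\omega=-dd^c\log\delta=\frac{dd^c\rho}{\delta}+\frac{d\rho\w d^c\rho}{\delta^2}.
\]
For $\eta$ we take the section of Henkin and Leiterer, see \cite{HL} and
\cite[Section 7]{GO}. It is holomorphic on $M\times M$, and in local
coordinates
\be \label{hl}
\eta=\z-z+\mathcal{O}(|\z-z|^2).
\ee
Its zeros away from the diagonal play no role here.

Cover $\bar D$ by finitely many coordinate patches. For some $r_0>0$, each
$a\in D$ is then the center of a coordinate ball $\{|z|<r_0\}$ in which $\rho$
and (\ref{hl}) satisfy uniform estimates. After a unitary change of the
coordinates $z=(z_1,z')$ we have $\partial\rho(a)=c_adz_1$ with $c_a\geq0$.
Write $\delta_a=\delta(a)$. Since $d\rho\neq0$ on $\partial D$,
\be \label{ca}
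c_a+\sqrt{\delta_a}\asymp1 .
\ee
For a small fixed $r>0$ we use the usual nonisotropic charts
\[
T_a(w)=(r\delta_aw_1,\,r\sqrt{\delta_a}\,w').
\]

\begin{lma} \label{spcbg}
The pair $(\omega,\eta)$ has bounded geometry, and $\delta\asymp\delta_a$ on
$T_a(\B)$.
\end{lma}

\begin{proof}
By Taylor's formula,
\[
\rho\circ T_a/\delta_a=-1+2rc_a\Re w_1+\mathcal{O}(r^2)
\]
in $C^4(\B)$. If $r$ is small, it follows that $T_a(\B)\subset D$, that
$\delta\asymp\delta_a$ there, and that $T_a^\ast\omega$ is bounded in $C^2$.
Let $\xi$ be a tangent vector of length one for $T_a^\ast\omega$. The first
term of $\omega$ gives $\sqrt{\delta_a}|\xi_1|+|\xi'|\lesssim1$. Since
\[
\partial(\rho\circ T_a)(\xi)/\delta_a=
rc_a\xi_1+\mathcal{O}(\sqrt{\delta_a}|\xi_1|+|\xi'|),
\]
the second term gives $c_a|\xi_1|\lesssim1$. By (\ref{ca}) we get
$|\xi|\lesssim1$, which proves a) in Definition \ref{bg}. Condition b) follows
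from (\ref{hl}), because $\|dT_a^{-1}\|\lesssim1/\delta_a$ and
$|T_a\tilde w-T_aw|^2\lesssim\delta_a|\tilde w-w|^2$.
\end{proof}

Next we construct the functions $b_a$. Let
\[
P_a(z)=c_az_1+\frac12\sum_{j,l}
\frac{\partial^2\rho}{\partial z_j\partial z_l}(a)z_jz_l
\]
be the Levi polynomial at $a$, and set $v_a=\delta_a-P_a$. If $r_0$ is small,
then
\be \label{rev}
2\Re v_a(z)\geq\delta_a+\delta(z)+c|z|^2, \qquad z\in\bar D,\ |z|<r_0 .
\ee
The quotient $g_a=\delta_a/v_a$ is the scalar part of the weight used in
\cite{BA} and \cite[Section 7]{GO}.

\begin{lma} \label{spcbump}
The hypotheses on $W$ and $b_a$ in Corollary \ref{bumps} hold with
$W=\delta^n$. The functions $b_a$ can be chosen smooth on $\bar D$, with
$b_a\lesssim|g_a|^{2n}$ for $|z|<r_0$ and $b_a\lesssim\delta_a^{2n}$
elsewhere.
\end{lma}

\begin{proof}
We may assume that $T_a(\B)\subset\{|z|<r_0/2\}$. We regard $w=T_a^{-1}(z)$ as
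a linear function of $z$ in the whole ball $|z|<r_0$. On $\bar D$, the
estimate (\ref{rev}) gives $\delta_a+|z|^2\lesssim|v_a|$. It follows that
$c_a|z_1|\lesssim|v_a|$ and $\sqrt{\delta_a}|z|\lesssim|v_a|$. By (\ref{ca}),
\[
1+|w|\lesssim|v_a|/\delta_a=1/|g_a| .
\]
The plurisubharmonic function
\[
h_a=|g_a|^{2n+2}(1+|w|^2)
\]
thus satisfies $h_a\lesssim|g_a|^{2n}$. On $T_a(\B)$ we have $|g_a|\asymp1$,
so there
\[
dd^ch_a\geq h_a\,dd^c\log h_a=h_a\,dd^c\log(1+|w|^2)\gtrsim\omega .
\]
Let $\theta$ be a fixed cutoff function in $\{|z|<r_0\}$ which equals $1$ for
$|z|\leq r_0/2$. For $|z|\geq r_0/2$ we have $|v_a|\gtrsim1$, so the
$C^2$-norm of $h_a$ is $\mathcal{O}(\delta_a^{2n})$ there. Hence
\[
b_a=C_1\theta h_a+C_2\delta_a^{2n}(\rho+\max\delta)
\]
is plurisubharmonic and satisfies $dd^cb_a\geq\omega$ on $T_a(\B)$, if we
choose first $C_1$ and then $C_2$ large.

It remains to show that $I_t(b_a)\lesssim\delta_a^n$. This is clear when
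$\delta_a$ is bounded from below. When $a$ is close to $\partial D$ and $r_0$
is small, $(\rho,\Im P_a,z')$ are real coordinates in the ball $|z|<r_0$. Then
(\ref{rev}) gives
\[
I_t(b_a)\lesssim\delta_a^{2n}+
\int_{\R\times\C^{n-1}}
\frac{\delta_a^{2n}\,dy\,dV(z')}{(\delta_a+|y|+|z'|^2)^{2n}}
\lesssim\delta_a^n . \qedhere
\]
\end{proof}

We must now compare $\int\delta^nd\mu$ with the Blaschke integral. With
$k=n-d$ and $d\geq1$ we have
\be \label{split}
\delta^n\omega^d=\delta^k(dd^c\rho)^d+
d\cdot\delta^{k-1}d\rho\w d^c\rho\w(dd^c\rho)^{d-1}.
\ee
The second term cannot be bounded pointwise by the first. It is controlled
after integration, as Malliavin \cite{MA} observed for hypersurfaces.

\begin{lma} \label{mall}
With $k=n-d$ we have
\[
\int_{X_d}\delta^n\omega^d=\frac nk\int_{X_d}\delta^k(dd^c\rho)^d .
\]
\end{lma}

\begin{proof}
The case $d=0$ is trivial. Otherwise, take smooth functions $\chi_j(t)$ which
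vanish near $0$, and whose derivatives are nonnegative and increase to
$kt^{k-1}$ for $t>0$. Since $\chi_j(\delta)$ has compact support in $D$,
Stokes' theorem on $X_d$ gives
\[
\int_{X_d}\chi_j'(\delta)\,d\rho\w d^c\rho\w(dd^c\rho)^{d-1}
=\int_{X_d}\chi_j(\delta)(dd^c\rho)^d .
\]
By monotone convergence, the integral of the second term in (\ref{split}) is
$d/k$ times that of the first.
\end{proof}

We have arrived at the main result.

\begin{thm} \label{main}
Let $D$ be a smoothly bounded strictly pseudoconvex domain in a Stein manifold
of dimension $n$. Let $X\neq D$ be an analytic subset such that
\be \label{blaschke}
\sum_{d=0}^{n-1}\int_{X_d}\delta^{\,n-d}\,d\sigma<\infty .
\ee
Then there are $f_1,\ldots,f_{n+1}\in N(D)$ with
\[
X=\{f_1=\cdots=f_{n+1}=0\}.
\]
The functions in $N(D)$ which vanish on $X$ generate its ideal at every
regular point and every isolated singular point.
\end{thm}

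\begin{proof}
On $X_d$ the measures $(dd^c\rho)^d$ and $d\sigma$ are comparable. By Lemma
\ref{mall}, condition (\ref{blaschke}) therefore says that
$\int\delta^nd\mu<\infty$. Lemmas \ref{spcbg} and \ref{spcbump} allow us to
apply Corollary \ref{bumps}.
\end{proof}

\begin{remark}
The first conclusion holds whatever the singularities of $X$ are. We do not
know whether the second holds at non-isolated singular points as well. For a
hypersurface without topological obstruction, the theorem of Henkin and Skoda
gives a single defining function, which our method does not.
\end{remark}

\section{An application: zero sets of Hardy functions}
\label{sechardy}

Let $\varrho$ be the Carnot--Carath\'eodory distance on $\partial D$, and let
$\pi$ be the nearest point projection to $\partial D$, defined near the
boundary. We recall that, in local coordinates,
\be \label{box}
\varrho(p,q)^2\asymp|p-q|^2+|\partial\rho(p)\cdot(q-p)| ,
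\ee
see \cite[Proposition 3.1]{BB}. In particular, small $\varrho$-balls of radius
$R$ have area $\asymp R^{2n}$. A finite measure on $D$ is a \emph{Carleson
measure} if it gives mass $\mathcal{O}(R^{2n})$ to each set
\[
\{z:\ \sqrt{\delta(z)}+\varrho(\pi(z),p)<R\}, \qquad p\in\partial D .
\]
When $X$ is a hypersurface, (\ref{split}) shows that the hypothesis of the
next theorem is the uniform Blaschke condition of \cite{VA}.

\begin{thm} \label{hardy}
If $\delta^n\mu$ is a Carleson measure, then $X$ is defined by functions in
$H^p(D)$ for some $p>0$.
\end{thm}

\begin{proof}
We show that $e^{\tau H}$ has bounded means for small $\tau>0$, where $H$ is
given by (\ref{H}). Finitely many terms of $H$ are bounded on $\bar D$, so we
may assume that all $a_j$ are close to the boundary. Write $\mu_j=\mu(Q_j)$,
$\delta_j=\delta(a_j)$ and $p_j=\pi(a_j)$. By (\ref{rev}) and (\ref{box}) we
have $|v_{a_j}(q)|\gtrsim\delta_j+\varrho(p_j,q)^2$ for $q\in\partial D$ in
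the coordinate ball at $a_j$. Lemma \ref{spcbump} thus gives
\[
b_{a_j}(q)\lesssim k_j(q):=
\left(\frac{\delta_j}{\delta_j+\varrho(p_j,q)^2}\right)^{2n},
\qquad q\in\partial D .
\]

We claim that $h=\sum\mu_jk_j$ has bounded mean oscillation with respect to
$\varrho$. Let $B$ be a $\varrho$-ball with center $q_0$ and radius $R$, and
put $R_j=\sqrt{\delta_j}+\varrho(p_j,q_0)$. On $Q_j$ we have
$\delta\asymp\delta_j$ and $\varrho(\pi(z),p_j)\lesssim\sqrt{\delta_j}$, so the
Carleson condition gives
\[
\sum_{R_j\leq R'}\mu_j\delta_j^n\lesssim(R')^{2n}, \qquad R'>0 .
\]
Since $\int k_j\,dS\lesssim\delta_j^n$, the terms of $h$ with $R_j\leq2R$ have
total integral $\mathcal{O}(R^{2n})$. If $2^lR<R_j\leq2^{l+1}R$ with $l\geq1$,
then the oscillation of $k_j$ on $B$ is
$\lesssim2^{-l}\delta_j^n(2^lR)^{-2n}$. These terms therefore have total
oscillation $\mathcal{O}(2^{-l})$. Summing over $l$ proves the claim.

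By the John--Nirenberg inequality on spaces of homogeneous type \cite{CW},
$e^{\tau h}$ is integrable on $\partial D$ for small $\tau$. Apply
(\ref{three}) to $e^{\tau H_J}$, where $H_J$ is a partial sum of (\ref{H}), and
let $t_1\to0$. For small $\tau$ we get a bound which is independent of $J$, so
$e^{\tau H}$ has bounded means.

Finally, let $f$ belong to the space $\mathcal{F}$ of Theorem \ref{general}.
For $0<p<2$, Young's inequality gives
\[
|f|^p\leq|f|^2e^{-C_0H}+e^{pC_0H/(2-p)} .
\]
If $pC_0/(2-p)\leq\tau$, then $f\in H^p(D)$ by Lemma \ref{means}.
\end{proof}

\section{The necessity of the Blaschke condition}
\label{secnec}

We call a sequence \emph{separated} if its mutual distances with respect to
$\omega$ are bounded from below. The following fact is known, cf.\ \cite{AM},
and it has a short proof in the present notation.

\begin{lma} \label{sep}
If $f\in N(D)$ is not identically zero and vanishes on a separated sequence
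$\{a_j\}$, then $\sum\delta(a_j)^n<\infty$.
\end{lma}

\begin{proof}
The hypersurface $Z=\{f=0\}$ satisfies $\int_Z\delta\,d\sigma<\infty$ by
Green's formula; this is the elementary half of the Henkin--Skoda theorem. By
Lemma \ref{mall} we get $\int_Z\delta^n\omega^{n-1}<\infty$. For a small
$s'>0$ the balls $B(a_j,s')$ are disjoint. Lelong's lower bound for the volume
of an analytic set, applied in the chart $T_{a_j}$, shows that each ball
contributes at least $c\,\delta(a_j)^n$ to the last integral.
\end{proof}

We say that $X$ has \emph{bounded local volume} if the function $m$ is
bounded. For discrete sets, this means that $X$ is a finite union of separated
sequences.

\begin{thm} \label{iff}
Let $D$ be as in Theorem \ref{main}, and let $X\neq D$ be an analytic subset
of bounded local volume. The following are equivalent:

a) $X$ satisfies the Blaschke condition (\ref{blaschke}).

b) $X$ is the common zero set of $n+1$ functions in $N(D)$.

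c) Some function in $N(D)$ which is not identically zero vanishes on $X$.
\end{thm}

\begin{proof}
By Theorem \ref{main}, a) implies b), and b) clearly implies c). Assume c),
and let $\{a_j\}$ be a maximal subset of $X$ with mutual distances at least
$s$. The balls $B(a_j,s)$ cover $X$, so
\[
\int\delta^nd\mu\lesssim\sum m(a_j)\delta(a_j)^n ,
\]
which is finite by Lemma \ref{sep}. Now a) follows from Lemma \ref{mall}.
\end{proof}

In the following examples, $D=\B$ and $\delta=1-|z|^2$.

\begin{ex}
The weight $\delta^k$ is optimal in every codimension $k=n-d$. Let
$\epsilon(t)>0$ be an increasing function which tends to $0$ with $t$. Choose
$t_l$ with $t_{l+1}<t_l/2$ and $\sum\epsilon(t_l)<\infty$. On the sphere
$\{\delta=t_l\}$ take a maximal set with mutual distances at least $s$; it has
$\asymp t_l^{-n}$ points. Together these sets form a separated sequence
$\{a_j\}$ such that
\[
\sum\delta(a_j)^n=\infty, \qquad
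\sum\delta(a_j)^n\epsilon(\delta(a_j))<\infty .
\]
Let $L_j$ be an affine complex $d$-plane through $a_j$ which is orthogonal to
the vector $a_j$. Then $L_j\cap\B$ is a ball of radius $\sqrt{\delta(a_j)}$ on
which $\delta\leq\delta(a_j)$. Thus $X=\bigcup L_j\cap\B$ is analytic, and
$\int_X\delta^k\epsilon(\delta)\,d\sigma<\infty$. By Lemma \ref{sep}, the only
Nevanlinna function which vanishes on $X$ is $0$.
\end{ex}

\begin{ex}
The Blaschke condition is also necessary for a class of sets whose local
volume may be unbounded. Let $k=n-d\geq2$, and let $X$ be a hypersurface in
$Y=\B\cap(\C^{d+1}\times\{0\})$. Suppose that $X$ is a common zero set of
functions in $N(\B)$. One of them, say $f$, is not identically zero on $Y$. The
submean inequality in the last $k-1$ variables gives
\[
\int_Y\delta^{k-2}\log^+|f|\,d\sigma<\infty .
\]
If $J(R)$ is the mean of $\log|f|$ over the sphere of radius $R$ in $Y$, it
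follows that $\int_{1/2}^1J(R)(1-R)^{k-2}dR<\infty$. By Jensen's formula,
$J'(R)$ is comparable to the volume of $X\cap\{|z|<R\}$ for $R\geq1/2$. Two
applications of Fubini's theorem now give $\int_X\delta^kd\sigma<\infty$.
\end{ex}

\begin{ex}
In general no volume condition is necessary. We adapt the example of \cite{CS}
to the ball in $\C^2$. Let $f_1(z_1)$ be a Blaschke product with simple zeros
$t_j\to1$, and let $p_j$ be arbitrary nonzero polynomials. If the numbers
$\epsilon_j>0$ are small enough, then
\[
f_2(z)=\sum_j\epsilon_j\,p_j(z_2)\frac{f_1(z_1)}{z_1-t_j}
\]
is bounded. The common zeros of $f_1$ and $f_2$ are the points
$(t_j,z_2)\in\B$ with $p_j(z_2)=0$, and their number can grow with $j$ as fast
as we please.
\end{ex}

\section{Zero sets in convex domains}
\label{secconvex}

Now let $D\subset\Cn$ be any smoothly bounded convex domain, and let $\rho$ be
a smooth convex defining function. Let $K(z)$ be the Bergman kernel of $D$ on
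the diagonal. In this section we take
\[
\omega=dd^c\log K, \qquad \eta=\z-z .
\]

\begin{thm} \label{convex}
Let $X\neq D$ be an analytic subset such that
\be \label{intrinsic}
\sum_{d=0}^{n-1}\int_{X_d}\frac{\omega^d}{\delta K}<\infty .
\ee
Then $X$ is defined by functions in $N(D)$.
\end{thm}

\begin{proof}
We use an affine normalization of the kind introduced by Frankel \cite{FR}.
Fix $a\in D$. The complex linear forms $\ell$ with $\Re\ell(z-a)<1$ on $D$
form a compact neighborhood of $0$. Choose $\ell_1,\ldots,\ell_n$ among them so
that their determinant has maximal modulus, and put $w_j=\ell_j(z-a)$. By
Cramer's rule, every such $\ell$ is a combination of the $\ell_j$ with
coefficients of modulus at most $1$. If $z\notin D$, then by convexity some
$\ell$ satisfies $\Re\ell(z-a)\geq1$. Hence
\be \label{sandwich}
\Big\{\sum|w_j|<1\Big\}\subset D\subset\{\Re w_1<1,\ldots,\Re w_n<1\}.
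\ee
Let $T_a(u)$ be the point with $w=u/(2\sqrt n)$. Since $\delta$ is concave and
positive, $\delta\asymp\delta(a)$ on $T_a(\B)$.

Let $\tilde K$ be the Bergman kernel of $D$ in the coordinates $w$. By the
first inclusion in (\ref{sandwich}) and the Cauchy estimates, $\tilde K$ and
its derivatives are uniformly bounded on $T_a(\B)$. Put
\[
F=\prod_{j=1}^n(2-w_j)^{-n-1}.
\]
By the second inclusion, $F$ and $w_jF$ have uniformly bounded $L^2$-norms in
these coordinates. We use their linear combinations in the extremal problems
which define the Bergman kernel and the Bergman metric, and find that
$\tilde K\gtrsim1$ and $\omega\gtrsim dd^c|w|^2$ on $T_a(\B)$. This proves a)
in Definition \ref{bg}, and b) is trivial since $T_a$ is affine. It also shows
that $K\asymp1/\vol(E_a)$ on $T_a(\B)$, where $E_a$ is the ellipsoid
$\{|w|<1\}$.

We take
\[
b_a=C|F|^2(1+|w|^2).
\]
As in Lemma \ref{spcbump}, $dd^cb_a\geq\omega$ on $T_a(\B)$ if $C$ is large.
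On $D$ we have $|2-w_j|\geq\max(1,|w_j|)$, so $b_a\lesssim(1+|w|^2)^{-n}$.

The ellipsoid $E_a$ contains a Euclidean ball with center $a$ and radius
$\gtrsim\delta(a)$. The area of its boundary is therefore
$\lesssim\vol(E_a)/\delta(a)$. The sets $\{\delta>t\}$ are convex, and surface
area is monotone under inclusion of convex sets. Thus the part of
$\{\delta=t\}$ where $|w|<R$ has area $\lesssim R^{2n-1}\vol(E_a)/\delta(a)$,
and
\[
I_t(b_a)\lesssim\sum_{l\geq0}2^{-2nl}\,2^{(2n-1)l}\,
\frac{\vol(E_a)}{\delta(a)}\lesssim\frac1{\delta(a)K(a)} .
\]
We can now apply Corollary \ref{bumps} with $W=1/(\delta K)$.
\end{proof}

\begin{remark}
If $D$ is strictly pseudoconvex as well, then $K\asymp\delta^{-n-1}$ and the
Bergman metric is comparable to $-dd^c\log\delta$, so (\ref{intrinsic}) is the
same as (\ref{blaschke}). For hypersurfaces, the integral in (\ref{intrinsic})
corresponds to the nonisotropic mass which is estimated by the Blaschke
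integral in \cite{BCD} when $D$ has finite type. We have not determined the
best Euclidean condition which implies (\ref{intrinsic}) in higher codimension.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} W. Alexandre, \emph{Zero sets of $H^p$ functions in convex
domains of finite type}, arXiv:1602.03848.

\bibitem{AM} E. Amar, \emph{A weak notion of strict pseudo-convexity.
Applications and examples}, arXiv:0906.1956.

\bibitem{BB} Z. Balogh and M. Bonk, \emph{Gromov hyperbolicity and the
Kobayashi metric on strictly pseudoconvex domains}, Comment. Math. Helv.
\textbf{75} (2000), 504--533.

\bibitem{BE} B. Berndtsson, \emph{Weighted estimates for $\dbar$ in domains in
$\Cn$}, Duke Math. J. \textbf{66} (1992), 239--255.

\bibitem{BA} B. Berndtsson and M. Andersson, \emph{Henkin--Ramirez formulas
with weight factors}, Ann. Inst. Fourier \textbf{32} (1982), 91--110.

\bibitem{BC} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping
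property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem{BL} Z. B\l ocki, \emph{Suita conjecture and the Ohsawa--Takegoshi
extension theorem}, Invent. Math. \textbf{193} (2013), 149--158.

\bibitem{BCD} J. Bruna, Ph. Charpentier and Y. Dupain, \emph{Zero varieties
for the Nevanlinna class in convex domains of finite type in $\Cn$}, Ann. of
Math. \textbf{147} (1998), 391--415.

\bibitem{CNS} D.-C. Chang, A. Nagel and E. M. Stein, \emph{Estimates for the
$\dbar$-Neumann problem in pseudoconvex domains of finite type in $\C^2$},
Acta Math. \textbf{169} (1992), 153--228.

\bibitem{CH} B.-Y. Chen, \emph{Weighted Bergman spaces and the
$\dbar$-equation}, Trans. Amer. Math. Soc. \textbf{366} (2014), 4127--4150.

\bibitem{CW} R. Coifman and G. Weiss, \emph{Extensions of Hardy spaces and
their use in analysis}, Bull. Amer. Math. Soc. \textbf{83} (1977), 569--645.

\bibitem{CS} M. Cornalba and B. Shiffman, \emph{A counterexample to the
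``transcendental Bezout problem''}, Ann. of Math. \textbf{96} (1972),
402--406.

\bibitem{CU} A. Cumenge, \emph{Zero sets of functions in the Nevanlinna or the
Nevanlinna--Djrbachian classes}, Pacific J. Math. \textbf{199} (2001), 79--92.

\bibitem{DE} J.-P. Demailly, \emph{Complex analytic and differential
geometry}, online book, Institut Fourier, Grenoble.

\bibitem{DM} K. Diederich and E. Mazzilli, \emph{Zero varieties for the
Nevanlinna class on all convex domains of finite type}, Nagoya Math. J.
\textbf{163} (2001), 215--227.

\bibitem{FN} J. E. Forn\ae ss and R. Narasimhan, \emph{The Levi problem on
complex spaces with singularities}, Math. Ann. \textbf{248} (1980), 47--72.

\bibitem{FR} S. Frankel, \emph{Applications of affine geometry to geometric
function theory in several complex variables I}, Proc. Sympos. Pure Math.
\textbf{52}, Part 2 (1991), 183--208.

\bibitem{GO} E. G\"otmark, \emph{Weighted integral formulas on manifolds},
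Ark. Mat. \textbf{46} (2008), 43--68.

\bibitem{HE} G. M. Henkin, \emph{H. Lewy's equation and analysis on a
pseudoconvex manifold II}, Math. USSR-Sb. \textbf{31} (1977), 63--94.

\bibitem{HL} G. M. Henkin and J. Leiterer, \emph{Global integral formulas for
solving the $\dbar$-equation on Stein manifolds}, Ann. Polon. Math.
\textbf{39} (1981), 93--116.

\bibitem{MA} P. Malliavin, \emph{Fonctions de Green d'un ouvert strictement
pseudoconvexe et in\'egalit\'e de Nevanlinna}, C. R. Acad. Sci. Paris S\'er. A
\textbf{278} (1974), 141--144.

\bibitem{SK1} H. Skoda, \emph{Sous-ensembles analytiques d'ordre fini ou
infini dans $\Cn$}, Bull. Soc. Math. France \textbf{100} (1972), 353--408.

\bibitem{SK2} H. Skoda, \emph{Valeurs au bord pour les solutions de
l'op\'erateur $d''$, et caract\'erisation des z\'eros des fonctions de la
classe de Nevanlinna}, Bull. Soc. Math. France \textbf{104} (1976), 225--299.

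\bibitem{VA} N. Th. Varopoulos, \emph{Zeros of $H^p$ functions in several
complex variables}, Pacific J. Math. \textbf{88} (1980), 189--246.

\bibitem{VI} G. Vigny, \emph{Lelong--Skoda transform for compact K\"ahler
manifolds and self-intersection inequalities}, arXiv:0711.3782.

\end{thebibliography}

\end{document}
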